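\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\calD}{\mathcal D}
\newcommand{\calG}{\mathcal G}
\newcommand{\calM}{\mathcal M}
\newcommand{\calS}{\mathcal S}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\Kbar}{{\overline K}}
\newcommand{\Ubar}{{\overline U}}
\newcommand{\Sha}{\operatorname{Sha}}
\def\Gal{\operatorname{Gal}}
\def\GL{\operatorname{GL}}
\def\Hom{\operatorname{Hom}}
\def\Br{\operatorname{Br}}
\def\Frob{\operatorname{Frob}}
\def\inv{\operatorname{inv}}
\def\ord{\operatorname{ord}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\defi}[1]{\textsf{#1}}

\newtheorem{thm}{Theorem}[section]
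\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}

\begin{document}

\title[Families for which the rank does not jump]{Families of abelian varieties and motives with infinitely many fibers for which the rank does not jump}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G10; Secondary 11G40, 14C25, 14J32}

\begin{abstract}
Let $V$ be the $\ell$-adic local system of a one-parameter family of abelian varieties, or of symplectic motives of any rank, over a number field $K$. The Tate classes of the family specialize into the Bloch--Kato Selmer group of each fiber. We prove that they make up the whole Selmer group for an adelically dense set of $t\in\PP^1(K)$, provided that $V$ is trivial modulo $\ell$, its singular fibers are split, and its nodal vanishing cycles span it modulo $\ell$. For such families of abelian varieties, the Tate conjecture is therefore equivalent to the adelic density of the fibers that have the generic rank and finite $\ell$-primary Tate--Shafarevich group. Over every number field we obtain, unconditionally, pencils of curves of every genus whose rank does not jump infinitely often, and nonisotrivial pencils of Calabi--Yau varieties of every odd dimension whose Selmer group vanishes infinitely often.
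\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field and let $A$ be an abelian variety over $K(T)$. It extends to an abelian scheme over a dense open $U\subseteq\PP^1_K$. Denote the rank of $A(K(T))$ by $r$. By N\'eron's specialization theorem, $A_t(K)$ has rank at least $r$ for all $t\in U(K)$ outside a thin set. For a nonisotrivial elliptic curve over $\QQ(T)$, the rank is conjectured to equal $r$ for infinitely many $t$, cf.~\cite{CP}. The first example was found by Zywina \cite{Z1}.

Upper bounds for ranks come from Selmer groups, and these see more than the sections of $A$. Fix a prime $\ell$, let $V$ be the rational $\ell$-adic Tate module of $A$, and set $\rho:=\dim H^1(U,V)$. Kummer theory gives $\rho\geq r$. The Tate conjecture predicts that $\rho=r$; when $A$ is the Jacobian of a fibered surface, this equality is the Tate conjecture for divisors on the surface. The corank of the $\ell^\infty$-Selmer group of $A_t$ is the dimension of the Bloch--Kato Selmer group $H^1_f(K,V_t)$. This leads to the following form of the problem, which makes sense for any family of motives.

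\begin{question}\label{Q:main}
Does specialization give an isomorphism $H^1(U,V)\xrightarrow{\sim}H^1_f(K,V_t)$ for infinitely many $t\in U(K)$?
\end{question}

We will give a positive answer for a class of families of unbounded rank and weight. Let $B\subseteq\PP^1(K)$ be a finite set, and define $U:=\PP^1_K-B$ and $\pi:=\pi_1(U)$. Let $\Lambda\neq0$ be a free $\ZZ_\ell$-module of finite rank with a continuous action of $\pi$ and a perfect alternating $\pi$-equivariant pairing $\ang{\ ,\ }\colon\Lambda\times\Lambda\to\ZZ_\ell(1)$. Set $V:=\Lambda\otimes\QQ_\ell$.

We say that $V$ is \defi{geometric} if it is a direct summand of $R^{2m-1}f_*\QQ_\ell(m)$ for some smooth projective morphism $f$ to $U$, and if the Weil--Deligne representation of $V_t$ is pure of weight $-1$ for every finite place $v$ and every $t\in U(K_v)$. The second condition is the weight-monodromy conjecture. It is known when the fibers of $f$ are abelian varieties \cite{SGA7,CI} or complete intersections in projective space \cite{Sch,BKV}.

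For $e\in B$, let $I_e$ be an inertia group at $e$ and let $\tau_e$ be a topological generator. Let $\Phi_e$ be the quotient of $(V/\Lambda)^{I_e}$ by its maximal divisible subgroup. For an abelian variety, it is the $\ell$-part of the component group of the N\'eron model. We call $e$ a \defi{node} if $\tau_e^2-1$ has rank one on $V$. Its \defi{vanishing cycle} $\delta_e$ is a generator of $\Lambda\cap(\tau_e^2-1)V$. We say that $\Lambda$ is \defi{split nodal} if the following hold:
\begin{itemize}
\item[(a)] $\pi$ acts trivially on $\Lambda/\ell\Lambda$,
\item[(b)] the vanishing cycles of the nodes span $\Lambda/\ell\Lambda$,
\item[(c)] for each $e\in B$, the group $\Gal_K:=\Gal(\Kbar/K)$ acts on $\Phi_e$ through a character $\eta_e\colon\Gal_K\to\{\pm1\}$.
\end{itemize}
Condition (c) is automatic at $e$ when $\tau_e$ acts as $\pm1$ or as a transvection, cf.~\S\ref{SS:nodes}. Our main result is the following. Throughout, \emph{dense} means dense in $\prod_v\PP^1(K_v)$.

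\begin{thm}\label{T:main}
Suppose that $V$ is geometric and that $\Lambda$ is split nodal. Then there is a dense set of $t\in U(K)$ for which specialization gives an isomorphism
\[
H^1(U,V)\xrightarrow{\sim}H^1_f(K,V_t)
\]
and for which $\Gal_K$ and $\pi$ have the same image in $\GL(V)$.
\end{thm}

For abelian varieties, this identifies the exact obstruction.

\begin{thm}\label{T:abelian}
Let $A$ be an abelian scheme over $U$ with a polarization of degree prime to $\ell$, and suppose that its $\ell$-adic Tate module is split nodal. Then the $\ell^\infty$-Selmer group of $A_t$ has corank $\rho$ for a dense set of $t\in U(K)$. Moreover, the following are equivalent:
\begin{itemize}
\item[(i)] $\rho=r$, as predicted by the Tate conjecture,
\item[(ii)] for a dense set of $t\in U(K)$, the group $A_t(K)$ has rank $r$ and $\Sha(A_t/K)[\ell^\infty]$ is finite.
\end{itemize}
\end{thm}

For example, the theorem applies with $\ell=2$ to the Jacobian of $y^2=\prod_{i=1}^{2g+2}(x-a_iT-b_i)$ for general $a_i,b_i\in K$. The total space is then of general type once $g\geq3$. Here is a family in every genus for which we can verify (i).

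\begin{thm}\label{T:jacobian}
Take $g\geq1$, distinct $a_1,\ldots,a_{2g}\in K^\times$, and $c,d\in K^\times$ with $c\neq a_i/a_j$ for all $i$ and $j$. Let $J/K(T)$ be the Jacobian of
\[
y^2=d(x-T)(x-cT)(x-a_1)\cdots(x-a_{2g}).
\]
Let $r\in\{0,1,2\}$ be the number of entries of $(d,\,cda_1\cdots a_{2g})$ that are squares in $K$. Then $J(K(T))$ has rank $r$. For a dense set of $t\in K$, the group $J_t(K)$ has rank $r$, the group $\Sha(J_t/K)[2^\infty]$ is finite, and $J_t$ has geometric endomorphism ring $\ZZ$.
\end{thm}

Theorem~\ref{T:main} also applies in higher weight. Take an odd $n\geq1$ and linear forms $h,h',h_1,\ldots,h_{2n+1}$ over $K$ in $n+1$ variables. Assume that any $n+1$ of $h',h_1,\ldots,h_{2n+1}$ are linearly independent, and that $h/h'$ takes distinct values at the points of $\PP^n$ where $n$ of the $h_i$ vanish. For $d\in K^\times$, consider the double covers of $\PP^n$ given by
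\[
X_t\colon\quad y^2=d\,(h-th')\,h_1\cdots h_{2n+1}.
\]
For general $t$ this is a Calabi--Yau variety with quotient singularities.

\begin{thm}\label{T:CY}
For all $d$ outside finitely many square classes, there is a dense set of $t\in K$ for which
\[
H^1_f\big(K,H^n(X_{t,\Kbar},\QQ_2(\tfrac{n+1}{2}))\big)=0.
\]
\end{thm}

When $n=3$, the variety $X_t$ has a Calabi--Yau resolution with the same $20$-dimensional $H^3$, cf.~\cite{GSSZ}. By \cite{NN} and purity, Abel--Jacobi classes lie in the Selmer group. So for these $t$, the rational $2$-adic Abel--Jacobi map vanishes on all homologically trivial $1$-cycles of the resolution that are defined over $K$.

Our specializations have the form $t=a/b$, where the elements $a-eb$ with $e\in B$ are prime away from a finite set of places that we choose. A theorem of Kai \cite{Kai} provides such pairs. We choose auxiliary primes at which $t$ is congruent to a node to a highly divisible order. Each of them changes one local condition by a single dimension and is invisible to the rest of the descent.

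The main difficulty is that the Tate--Shafarevich group of the generic fiber can survive in the Selmer groups of the $V_t$. A first descent then does not bound the rank correctly. We instead run the descent to all orders. We show that if $z$ is an infinitely divisible Selmer class and $\ell z$ comes from the generic fiber, then so does $z$. The tool is a formula for the Cassels--Tate pairing of two generic classes in terms of a fixed finite set of places.

\subsection{Some earlier results}

Koymans and Pagano \cite{KP1,KP2} and Zywina \cite{Z1,Z2,Z3} introduced the combination of descent with linear patterns of primes to compute ranks. The closest earlier result is Zywina's general theorem \cite[\S4]{Z4}, which gives ranks $0\leq r\leq4$ over every number field. It concerns elliptic surfaces with a point of order $2$ and rational singular fibers, and its hypotheses force geometric genus $0$. Further isotrivial examples are in \cite{Sav,AW}.

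In higher dimension, Koymans and Morgan \cite{KM} constructed Jacobians of rank $1$ in every genus, and Gajovi\'c and Park \cite{GP} constructed Jacobians of rank $2$. Smith \cite{Sm} controls $\ell^\infty$-Selmer groups to all orders in families of twists, which are isotrivial. We know of no earlier answer to Question~\ref{Q:main} for a nonisotrivial family of motives of weight greater than $1$.

Several ideas below are borrowed. Comparing the Selmer groups of fibers with a generic Selmer group by means of prime values is Swinnerton-Dyer's method \cite{CSS}, and Harpaz \cite{Hz} brought the Cassels--Tate pairing into it. Lowering a Selmer group one prime at a time follows Mazur and Rubin \cite{MR}, and our auxiliary primes behave like the level-raising primes of Bertolini and Darmon \cite{BD}. The pairing of \S\ref{S:pairing} is a group-theoretic form of the homogeneous space definition of the Cassels--Tate pairing, cf.~\cite{PS,Fl}. Spreading it over $U$ through the vanishing of an $H^3$ follows Harari \cite{Ha}. The injectivity of specialization is Serre's Frattini argument \cite[\S10.6]{Se1}; see also \cite{ST}.

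\subsection{Aside: the hypotheses}

The essential hypotheses are geometric. Consider a family of abelian varieties, with a polarization of degree prime to $\ell$, whose geometric monodromy is trivial modulo $\ell$ and satisfies (b). After a finite extension of $K$, the singular points become rational and (a) and (c) hold. So Theorem~\ref{T:abelian} applies over every sufficiently large number field, whatever the other singular fibers are.

We do not prove that the fibers without a jump have positive density when ordered by height. We also say nothing about families with large monodromy modulo every prime; a descent for these involves the class groups of varying number fields.

\section{Local computations}\label{S:local}

Until the end of \S\ref{S:proof}, fix $\Lambda$ as in Theorem~\ref{T:main}. After changing the coordinate $T$, we may assume that $B\subseteq\OO_K$. Set $L_e(a,b):=a-eb$. Let $R$ be the group generated by the functions $(T-e)/(T-e')$ with $e,e'\in B$, so $\OO(U)^\times=K^\times\times R$. Let $\pi^g\subseteq\pi$ be the geometric fundamental group. A vector of $V$ fixed by $\pi^g$ is orthogonal to every $\delta_e$, so $V^{\pi^g}=0$ by (b). Therefore, $H^1(U,V)=H^1(\pi^g,V)^{\Gal_K}$.

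Set $W:=V/\Lambda$ and $M:=\Lambda/\ell\Lambda\cong W[\ell]$. By (a), $K$ contains a primitive $\ell$-th root of unity, which we fix. Kummer theory then gives
\[
H^1(U,M)=\OO(U)^\times\otimes M\quad\text{and}\quad H^1(k,M)=k^\times\otimes M
\]
for any field $k\supseteq K$. We write these groups additively. Let $\iota$ be the natural map from $H^1(-,M)$ onto $H^1(-,W)[\ell]$. For $w\in k^\times\otimes M$ and $\delta\in M$, the pairing gives an element $\ang{w,\delta}\in k^\times/(k^\times)^\ell$. For a finite place $v$ and $w\in K_v^\times\otimes M$, we have $\ord_v(w)\in M$.

Let $G_v$ be the absolute Galois group of $K_v$. A point $t\in U(K_v)$ gives a homomorphism $G_v\to\pi$, and hence specializations $x\mapsto x(t)$ of cohomology classes. Purity and local duality have the following standard consequences, cf.~\cite[\S3]{BK}:
\begin{itemize}
\item $H^0(K_v,V_t)=0$ for all finite $v$,
\item $H^1(K_v,V_t)=0$ for all $v\nmid\ell$,
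\item for $v\mid\ell$, the space $H^1_f(K_v,V_t)$ is its own annihilator, has dimension $\frac12[K_v:\QQ_\ell]\dim V$, and consists of the classes of the de Rham extensions.
\end{itemize}
We say that $x\in H^1(U,W)$ is \defi{soluble} at $t\in U(K_v)$ if $x(t)$ lies in the image of $H^1_f(K_v,V_t)$. For $v\nmid\ell$, this means that $x(t)=0$.

\subsection{A criterion for solubility}

Call a finite set $S$ of places \defi{large} if it contains the archimedean places, the primes dividing $\ell\prod_{e\neq e'}(e-e')$, the primes of norm at most $|B|$ and the primes where some $\eta_e$ ramifies, if the ring $\OO_S$ of $S$-integers is a PID, and if $\pi$ acts on $\Lambda$ through $\pi_S:=\pi_1(\PP^1_{\OO_S}-B)$. Large sets exist since $V$ is geometric. Any cocycle $\pi\to W$ factors through some $\pi_S$.

For each $e\in B$, choose a local parameter $u_e=(T-e)/(T-e')$ with $e'\in B$. A compatible system of roots of $u_e$ writes the absolute Galois group of $K((u_e))$ as $D_e=I_e\rtimes\Gal_K$ with $I_e=\hat\ZZ(1)$. We have a homomorphism $D_e\to\pi$.

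Take a large $S$, a place $v\notin S$, and $t=[a:b]\in U(K_v)$ with $a,b\in\OO_v$ coprime. We say that $t$ \defi{meets} $e$ if its \defi{multiplicity} $\ord_vL_e(a,b)$ is positive. This happens for at most one $e$. If $t$ meets no point of $B$, then $G_v\to\pi_S$ is unramified. If $t$ meets $e$, then $G_v\to\pi_S$ is the composite of
\begin{equation}\label{E:tangential}
G_v\to D_e,\qquad\sigma\mapsto(\kappa_t(\sigma),\sigma)
\end{equation}
with $D_e\to\pi_S$, up to conjugation by an element that fixes the $\ell$-power roots of unity. Here $\kappa_t$ is a Kummer cocycle of $u_e(t)$. Indeed, both maps factor through the fundamental group of $\OO_v[[u_e]][1/u_e]$, which by Abhyankar's lemma is $\hat\ZZ^{(p')}(1)\rtimes\hat\ZZ$, where $p$ is the residue characteristic. The same description shows that $\Gal_K\subseteq D_e\to\pi_S$ is unramified outside $S$.

Take $x\in H^1(U,W)$ and choose a cocycle for it. Let $W_x$ be the set $W$ with the affine action $g*w=gw+x(g)$. Let $W_e^0$ be the image of $V^{I_e}$ in $W$, and define
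\[
\Sigma_e(x):=W_x^{I_e}/W_e^0 .
\]
This is a $\Gal_K$-set that is either empty or a torsor under $\Phi_e$.

\begin{lemma}\label{L:criterion}
Suppose that $x$ factors through $\pi_S$. Take $v\notin S$ and $t\in U(K_v)$.
\begin{itemize}
\item[(i)] If $t$ meets no point of $B$, then $x$ is soluble at $t$.
\item[(ii)] Suppose that $t$ meets $e$. If $\Frob_v$ has a fixed point in $\Sigma_e(x)$, then $x$ is soluble at $t$. The converse holds when the multiplicity is $1$.
\item[(iii)] For each $e\in B$, the map $\Frob_v-1$ is invertible on $V^{I_e}$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (iii) follows from (\ref{E:tangential}) and the vanishing of $H^0(K_v,V_t)$ for any $t$ that meets $e$. The class $x$ is soluble at $t$ exactly when $G_v$ has a fixed point in $W_x$. In (i), the action is unramified and $\Frob_v-1$ is surjective on $W$, so there is a fixed point.

Now consider (ii). If $\Frob_v$ preserves a coset of $W^0_e$ in $W_x^{I_e}$, then it fixes a point of this coset by (iii). That point is fixed by $G_v$. When the multiplicity is $1$, the image of $G_v$ in $\pi_S$ contains the images of $I_e$ and $\Frob_v$, which gives the converse.
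\end{proof}

\subsection{Tate classes and continuity}

Let $H^1_!$ denote the image of compactly supported cohomology in ordinary cohomology.

\begin{lemma}\label{L:tate}
We have $H^1(U,V)=H^1_!(U_\Kbar,V)^{\Gal_K}$. For every place $v$ and every $t\in U(K_v)$, specialization maps $H^1(U,V)$ into $H^1_f(K_v,V_t)$.
\end{lemma}
\begin{proof}
The representation $H^1(I_e,V)=V_{I_e}(-1)$ is dual to $V^{I_e}$, so it has no $\Gal_K$-invariants by Lemma~\ref{L:criterion}(iii). Thus every class in $H^1(U,V)$ is trivial on each $I_e$, which proves the first claim.

For the second, we may assume that $v\mid\ell$. Set $\Ubar:=U_{\Kbar_v}$. The space $Z$ of cocycles $\pi^g\to V$, with $G_v$ acting through $t$, is the relative cohomology group $H^1(\Ubar,t;V)$. It sits in an exact sequence
\[
0\to V_t\to Z\to H^1(\Ubar,V)\to0 .
\]
The preimage $Z_!$ of $H^1_!(\Ubar,V)$ is the image of $H^1_c(\Ubar-\{t\},V)$. By the Leray spectral sequence, $Z_!$ is a subquotient of $H^{2m}_c(f^{-1}(\Ubar-\{t\}),\QQ_\ell(m))$. It is therefore de Rham \cite{Ki}.

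Let $\xi\colon\pi\to V$ be a cocycle and let $z\in Z_!$ be its restriction to $\pi^g$. The cocycle relation gives $(\sigma z-z)(g)=(g-1)\xi(\sigma)$ for $\sigma\in G_v$ and $g\in\pi^g$. So $\xi(t)$ is either trivial or the class of the extension $V_t+\QQ_\ell z\subseteq Z_!$, which is de Rham.
\end{proof}

Suppose that $t_n\to t$ in $U(K_v)$. By Krasner's lemma, we may choose the corresponding homomorphisms $G_v\to\pi$ so that they converge uniformly. We always do so.

\begin{lemma}\label{L:continuity}
\hfill
\begin{itemize}
\item[(i)] Let $\xi_n\colon G_v\to V_{t_n}$ be uniformly bounded cocycles whose classes lie in $H^1_f$. Then a subsequence converges uniformly to a cocycle whose class lies in $H^1_f(K_v,V_t)$.
\item[(ii)] For $x\in H^1(U,W)$, the set of $t\in U(K_v)$ at which $x$ is soluble is open and closed.
\end{itemize}
\end{lemma}
\begin{proof}
The group $G_v$ is topologically finitely generated, so a subsequence of the $\xi_n$ converges uniformly to a cocycle. This proves (i) when $v\nmid\ell$. When $v\mid\ell$, the corresponding extensions form a family of representations over the Banach algebra of convergent sequences in $\QQ_\ell$. In such a family, the locus that is de Rham with Hodge--Tate weights in a fixed interval is closed \cite[Th\'eor\`eme~B]{BC}. So the limit is de Rham, and (i) follows.

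For archimedean $v$, solubility is constant on each component of $U(K_v)$. Suppose that $v$ is finite, and lift $x$ to $H^1(U,W[\ell^k])$ for some $k$. For large $n$, the $G_v$-modules $W_{t_n}[\ell^k]$ and $W_t[\ell^k]$ agree, and so do the specializations of this lift. Let $F_t\subseteq H^1(K_v,W_t[\ell^k])$ be the group of classes whose image in $H^1(K_v,W_t)$ comes from $H^1_f(K_v,V_t)$. It suffices to show that $F_{t_n}=F_t$ for large $n$.

The group $F_t$ is the reduction modulo $\ell^k$ of the preimage of $H^1_f(K_v,V_t)$ in $H^1(K_v,\Lambda_t)$. So (i) gives $F_{t_n}\subseteq F_t$ for large $n$. This description also gives
\[
|F_t|=|H^0(K_v,W_t)/\ell^k|\cdot\ell^{k\dim H^1_f(K_v,V_t)} .
\]
The group $H^0(K_v,W_t)$ is finite, so it equals $H^0(K_v,W_{t_n})$ for large $n$. Hence $|F_{t_n}|=|F_t|$.
\end{proof}

\subsection{Primes at a node}\label{SS:nodes}

Let $e$ be a node. Then $\tau_e^2$ is a transvection along $\delta_e$ and $\tau_e\delta_e=\pm\delta_e$. Let $\chi$ be the cyclotomic character. The group $\Gal_K\subseteq D_e$ acts on $\ZZ_\ell\delta_e$ by a character $\psi$, and the relation $\sigma\tau_e\sigma^{-1}=\tau_e^{\chi(\sigma)}$ gives $\psi^2=\chi^2$. So $\psi=\varepsilon_e\chi$ with $\varepsilon_e^2=1$.

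If $\tau_e$ is itself a transvection, then $w\mapsto\ang{w,\delta_e}$ embeds $\Phi_e$ in $\QQ_\ell/\ZZ_\ell(1)$ and shows that $\Gal_K$ acts on $\Phi_e$ by $\varepsilon_e$. At a point $e\in B$ where $\tau_e=\pm1$, the group $\Phi_e$ is $0$ or $M$. So (a) implies (c) at such points, as claimed in the introduction.

Let $N$ be a multiple of $2\ell$ and let $\q$ be a prime outside a large set. We say that a pair $(a,b)$ of coprime elements of $\OO_\q$ is \defi{adapted} to the node $e$ if $\ord_\q L_e(a,b)=N$ and $L_{e'}(a,b)/L_e(a,b)$ is an $N$-th power in $K_\q$ for all $e'\in B$. This is an open condition, and it is preserved when $(a,b)$ is scaled by a unit.

\begin{lemma}\label{L:adapted}
Let $Y\subseteq H^1(U,W)$ be a finite subgroup. There is a multiple $N$ of $2\ell\prod_e|\Phi_e|$ and a finite Galois extension $K_1/K$ such that the following hold for all but finitely many primes $\q$ that split completely in $K_1$ and for every node $e$.
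\begin{itemize}
\item[(i)] There is a pair in $\OO_\q^2$ adapted to $e$.
\item[(ii)] If $(a,b)$ is adapted to $e$ and $t=[a:b]$, then $Y$ and $R\otimes M$ specialize to $0$ at $t$.
\item[(iii)] For such $t$ and for $w\in K_\q^\times\otimes M$, we have $\iota(w)=0$ in $H^1(K_\q,W_t)$ if and only if $\ang{w,\delta_e}$ is trivial and $\ord_\q(w)\in\FF_\ell\delta_e$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $N$ and $K_1$ so that cocycles representing $Y$ vanish on $NI_e\rtimes\Gal_{K_1}$ for each node $e$. Enlarge $K_1$ so that it trivializes the $\varepsilon_e$ and contains the $N$-th roots of all $e-e'$ with $e\neq e'$ in $B$. For almost all $\q$ split in $K_1$, any coprime pair for which $u_e(t)$ is the $N$-th power of a uniformizer is adapted to $e$. This proves (i). For an adapted pair, we may take $\kappa_t$ in (\ref{E:tangential}) to have values in $NI_e$. This proves (ii) for $Y$, and (ii) for $R\otimes M$ holds by definition.

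Let $F$ be the kernel of $\iota$ on $K_\q^\times\otimes M$. It is the image of $H^0(K_\q,W_t)$ under the connecting map. Since $H^0(K_\q,W_t)$ is finite with $\ell$-torsion $M$, we have $|F|=|M|$. Inertia acts through powers of $\tau_e^2$, so the connecting cocycles take values in $\FF_\ell\delta_e$ on inertia. Thus $\ord_\q(F)\subseteq\FF_\ell\delta_e$.

The group $F$ is also the image of the torsion group $H^1(K_\q,\Lambda_t)$. It is therefore isotropic for the local Tate pairing. Since $\ZZ_\ell\delta_e\cong\ZZ_\ell(1)$ as a $G_\q$-module, $F$ contains $K_\q^\times\otimes\delta_e$. So $\ang{w,\delta_e}$ is trivial for all $w\in F$. The two conditions in (iii) define a group of order $|M|$ that contains $F$, so it equals $F$.
\end{proof}

\subsection{The generic Selmer group}

Let $\calG$ be the group of $x\in H^1(U,W)$ that are soluble at every $t\in U(K_v)$ for all but finitely many $v$. Let $\calD$ be the image of $H^1(U,V)$ in $H^1(U,W)$. It is the maximal divisible subgroup \cite[Proposition~2.3]{Ta}. Its elements are soluble everywhere by Lemma~\ref{L:tate}.

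\begin{lemma}\label{L:generic}
\hfill
\begin{itemize}
\item[(i)] If $x\in\calG$, then $\Gal_K$ has a fixed point in $\Sigma_e(x)$ for every $e\in B$.
\item[(ii)] The group $\calG/\calD$ is finite.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma~\ref{L:criterion}(ii) and the Chebotarev density theorem, each element of $\Gal_K$ has a fixed point in $\Sigma_e(x)$. The elements of $\ker\eta_e$ act by translations, so they act trivially. Thus $\Gal_K$ acts through a group of order at most $2$, and (i) follows.

Write an element of $\calG[\ell]$ as $\iota(c+f)$ with $c\in K^\times\otimes M$ and $f\in R\otimes M$. Apply Lemma~\ref{L:adapted} with $Y=0$. For each node $e$, the class $\ang{c,\delta_e}$ is trivial at almost all primes split in $K_1$, and hence is trivial over $K_1$. By (b), $c$ lies in the finite kernel of $K^\times\otimes M\to K_1^\times\otimes M$. So $\calG[\ell]$ is finite. Therefore, $\calG$ is the sum of a divisible group and a finite group, which proves (ii).
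\end{proof}

\section{The Cassels--Tate pairing in the family}\label{S:pairing}

Let $\mu$ be the group of $\ell$-power roots of unity, so $W=\Hom(\Lambda,\mu)$. Fix a cocycle $\lambda\colon\pi\to W$ for which the class of $\alpha:=\ell\lambda$ lies in $\calG$. Define
\[
\Pi:=\{(y,g)\in V\rtimes\pi: y+\Lambda=\alpha(g)\}.
\]
This is a profinite extension of $\pi$ by $\Lambda$. Since $\pi$ acts trivially on $M$, we have a homomorphism
\[
\varphi\colon\Pi\to M,\qquad(y,g)\mapsto(\ell^{-1}y+\Lambda)-\lambda(g).
\]
Its restriction to $\Lambda$ is reduction modulo $\ell$.

Let $G\to\pi$ be a homomorphism of profinite groups and set $\Pi_G:=\Pi\times_\pi G$. The Hochschild--Serre spectral sequence gives an exact sequence
\begin{equation}\label{E:HS}
H^2(G,\mu)\to\ker\big(H^2(\Pi_G,\mu)\to H^2(\Lambda,\mu)\big)\to H^1(G,W)\to H^3(G,\mu)
\end{equation}
that is functorial in $G$. We say that $\Xi\in H^2(\Pi_G,\mu)$ is \defi{attached} to $x\in H^1(G,W)$ if it maps to $x$ in (\ref{E:HS}). The spectral sequence is multiplicative, so with a suitable choice of sign we have:
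\begin{itemize}
\item[($*$)] if $\theta\colon\Pi_G\to\Lambda$ is a cocycle that restricts to multiplication by $n$ on $\Lambda$, then $\theta\cup x$ is attached to $nx$.
\end{itemize}

A \defi{section} over $G$ is a lift $s\colon G\to\Pi$. Equivalently, it is a cocycle $G\to V$ that lifts $\alpha$. If $s$ and $s'$ are sections and $\Xi$ is attached to $x$, then
\begin{equation}\label{E:difference}
s'^*\Xi-s^*\Xi=(s'-s)\cup x .
\end{equation}
Indeed, take $\theta(y,g)=y-s(g)$ in ($*$); then $\Xi-\theta\cup x$ is inflated from $G$.

We have $H^3(\pi,\mu)=0$. To see this, note that $\pi^g$ is free and that $\Hom(\pi^g,\mu)=R\otimes\QQ_\ell/\ZZ_\ell$ has trivial Galois action. So it suffices to know that $H^2(K,\QQ_\ell/\ZZ_\ell)$ and $H^3(K,\mu)\subseteq H^3(K,\Kbar^\times)$ vanish, and these are theorems of Tate, cf.~\cite[\S6]{Se3} and \cite[(8.3.11)]{NSW}.

Now fix $x\in H^1(U,W)$ with $\Sigma_e(x)\neq\emptyset$ for all $e\in B$. By (\ref{E:HS}), we can choose $\Xi\in H^2(\Pi,\mu)$ attached to $x$. Let $\Pi_S\subseteq V\rtimes\pi_S$ be the image of $\Pi$.

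\begin{lemma}\label{L:sections}
There are characters $\chi_e\in H^1(K,\QQ_\ell/\ZZ_\ell)$ for $e\in B$, and a large set $S$, with the following property. Take $v\notin S$ and $t=[a:b]\in U(K_v)$ with $a,b\in\OO_v$ coprime. Then there is a section $s_v$ over $G_v$ such that
\[
\inv_v(s_v^*\Xi)=\sum_{e\in B}\inv_v(L_e(a,b),\chi_e).
\]
If $\ell$ divides $\ord_vL_e(a,b)$ for all $e$, then $\varphi\circ s_v$ is unramified.
\end{lemma}
\begin{proof}
Take $S$ so that $\lambda$ factors through $\pi_S$ and $\Xi$ is inflated from $\Pi_S$. A section is then the same as a lift of $G_v\to\pi_S$ to $\Pi_S$. If $t$ meets no point of $B$, we can choose a lift $s_v$ that factors through $\hat\ZZ$. It has the required properties since $H^2(\hat\ZZ,\mu)=0$, once $S$ contains the primes where the $\chi_e$ ramify.

We now define $\chi_e$. The group $\Pi$ acts on $V$ by affine maps that lift the action on $W_\alpha$. By Lemma~\ref{L:generic}(i), there is a $y\in V$ whose image in $W_\alpha$ is fixed by $I_e$ and gives a $\Gal_K$-fixed point of $\Sigma_e(\alpha)$. Set $E:=y+V^{I_e}$. Let $\tilde I\subseteq\Pi_{D_e}$ consist of the elements over $I_e$ that fix $E$ pointwise. It maps isomorphically onto $I_e$. Let $H\subseteq\Pi_{D_e}$ consist of the elements over $\Gal_K\subseteq D_e$ that preserve $E$. By our choice of $y$, the map $H\to\Gal_K$ is surjective, and its kernel is $\Lambda^{I_e}$. The group $H$ normalizes $\tilde I$.

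Let $\kappa\colon\tilde I\rtimes H\to\hat\ZZ(1)$ be the projection to $\tilde I$; it is a cocycle. Since $H^2(\tilde I,\mu)=0$, the analogue of (\ref{E:HS}) for $\tilde I\rtimes H$ gives
\[
\Xi|_{\tilde I\rtimes H}=\operatorname{inf}(\Xi|_H)+\kappa\cup\chi_e
\]
for a unique $\chi_e\in H^1(H,\QQ_\ell/\ZZ_\ell)$. The class $x$ is trivial on $I_e$ because $\Sigma_e(x)\neq\emptyset$. By (\ref{E:HS}), $\Xi$ vanishes on $\Pi_{I_e}$, and hence on $\tilde I\times\Lambda^{I_e}$. So $\chi_e$ vanishes on $\Lambda^{I_e}$ and is a character of $\Gal_K$. Enlarge $S$ so that each $\chi_e$ is unramified outside $S$.

Suppose that $t$ meets $e$. After conjugating, we may assume that $G_v\to\pi_S$ is given by (\ref{E:tangential}). The map $G_v\subseteq\Gal_K\subseteq D_e\to\pi_S$ factors through $\hat\ZZ$. Lifting Frobenius to an element of $\Pi_S$ that preserves $E$, we obtain a lift $h\colon G_v\to H$ whose composite with $H\to\Pi_S$ factors through $\hat\ZZ$. Define $s_v(\sigma):=\kappa_t(\sigma)h(\sigma)$, where $\kappa_t(\sigma)$ is viewed in $\tilde I$. We have $h^*\Xi=0$, so $s_v^*\Xi=(u_e(t),\chi_e)$. This gives the formula, since the $L_{e'}(a,b)$ with $e'\neq e$ are units. If $\ell$ divides the multiplicity, then $\kappa_t$ maps inertia into $\ell\tilde I$, so $\varphi\circ s_v$ is unramified.
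\end{proof}

Take any place $v$ and any $t\in U(K_v)$ at which $\alpha$ and $x$ are both soluble. There is a section $s$ over $G_v$ whose class lies in $H^1_f(K_v,V_t)$. We call it a \defi{Selmer section}; for $v\nmid\ell$, every section is one. Define
\[
j_v(t):=\inv_v(s^*\Xi).
\]
It does not depend on $s$, by (\ref{E:difference}) and the isotropy of $H^1_f$. It is locally constant in $t$. Indeed, $\Xi$ comes from a finite quotient of $\Pi$, and Selmer sections over points $t_n\to t$ have a subsequence that converges to a Selmer section over $t$ by Lemma~\ref{L:continuity}(i).

Take $S$ as in Lemma~\ref{L:sections}, or any larger finite set. Take coprime $a,b\in\OO_S$ with $t=[a:b]\in U(K)$, and suppose that $\alpha$ and $x$ are soluble at $t$ at every $v\in S$. Define
\begin{equation}\label{E:beta}
\beta_{\lambda,x}(a,b):=\sum_{v\in S}\Big(j_v(t)-\sum_{e\in B}\inv_v(L_e(a,b),\chi_e)\Big).
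\end{equation}
Let $s_v$ be a Selmer section for $v\in S$ and the section of Lemma~\ref{L:sections} for $v\notin S$. Global reciprocity gives
\begin{equation}\label{E:beta2}
\beta_{\lambda,x}(a,b)=\sum_v\inv_v(s_v^*\Xi),
\end{equation}
where the sum is now over all places. By (\ref{E:HS}) and reciprocity, this sum is unchanged when $\Xi$ is replaced by any class on $\Pi_{\Gal_K}$ attached to $x(t)$.

For $t\in U(K)$, let $\calS_t$ be the image of $H^1_f(K,V_t)$ in $H^1(K,W_t)$. It is a divisible group.

\begin{lemma}\label{L:duality}
Keep the above assumptions on $(a,b)$.
\begin{itemize}
\item[(i)] If $x(t)\in\calS_t$, then $\beta_{\lambda,x}(a,b)=0$.
\item[(ii)] Suppose that $\beta_{\lambda,x}(a,b)=0$ and that $x$ is soluble at $t$ at every place other than a prime $\q\notin S$. Suppose that $\ell$ divides $\ord_\q L_e(a,b)$ for all $e$, and that $x(t)=\iota(c)$ over $K_\q$ with $c\in\OO_\q^\times\otimes M$. If $w\in K^\times\otimes M$ satisfies $\lambda(t)+\iota(w)\in\calS_t$, then $\ang{c,\ord_\q(w)}$ is trivial.
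\end{itemize}
\end{lemma}
\begin{proof}
We first prove (i). Choose $n\geq1$ that kills the cocycle $\alpha$, and write $x(t)=nx_1$ with $x_1\in\calS_t$. The cocycle $\theta(y,g):=ny$ takes values in $\Lambda$, and $\theta\cup x_1$ is attached to $x(t)$ by ($*$). So we may use it in place of $\Xi$ in (\ref{E:beta2}). Each term $\inv_v(ns_v\cup x_1)$ vanishes by the isotropy of $H^1_f$.

We now prove (ii). There is a cocycle $\xi\colon\Gal_K\to V_t$, with class in $H^1_f(K,V_t)$, that lifts the cocycle $\lambda(t)+w$. Then $s:=\ell\xi$ is a section over $\Gal_K$ with $\varphi\circ s=w$, and it is a Selmer section at every place. Reciprocity gives $\sum_v\inv_v(s^*\Xi)=0$. For $v\neq\q$, we have $\inv_v(s^*\Xi)=\inv_v(s_v^*\Xi)$ since $x$ is soluble at $v$. Comparing with (\ref{E:beta2}), the same equality holds at $\q$.

By (\ref{E:difference}), we deduce that over $K_\q$,
\[
0=(s-s_\q)\cup\iota(c)=(w-\varphi\circ s_\q)\cup c .
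\]
The classes $\varphi\circ s_\q$ and $c$ are both unramified, so their cup product vanishes. Hence $w\cup c=0$. The formula for the tame symbol shows that $\ang{c,\ord_\q(w)}$ is trivial.
\end{proof}

\section{Main computation}\label{S:main}

We will use Kai's extension to number fields of the theorem of Green, Tao and Ziegler. The following form is \cite[Proposition~13.2]{Kai}, with the signs at the real places prescribed as Kai's main theorem allows; see also \cite{Z3} and \cite[\S2]{Z4}.

\begin{thm}[Kai]\label{T:Kai}
Let $S$ be large. For $v\in S$, let $\Omega_v\subseteq K_v^2$ be a nonempty open set. For archimedean $v$, assume that $\Omega_v$ is stable under the identity component of $K_v^\times$. Then there are $a,b\in\OO_S$, with $(a,b)\in\Omega_v$ for all $v\in S$, such that the $L_e(a,b)$ with $e\in B$ generate distinct nonzero prime ideals of $\OO_S$.
\end{thm}

Let $S_0$ be any large set such that every element of $\calG$ is soluble on all of $U(K_v)$ for $v\notin S_0$. Such sets exist by Lemma~\ref{L:generic}(ii). For each $v\in S_0$, fix any pair $(a_v,b_v)\in K_v^2$ that defines a point $t_v:=[a_v:b_v]$ of $U(K_v)$. Define
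\[
\Gamma:=\{x\in\calG: x\text{ is soluble at $t_v$ for all }v\in S_0\}.
\]
It contains $\calD$ with finite index. In this section, we construct $t\in U(K)$ arbitrarily close to the $t_v$ for which $\calS_t$ lies in the specialization $\Gamma(t)$.

\begin{lemma}\label{L:lift}
There is a finite subgroup $Y\subseteq H^1(U,W)$ with $\Gamma=\calD+\ell Y$.
\end{lemma}
\begin{proof}
It suffices to show that each $x\in\Gamma$ is divisible by $\ell$ in $H^1(U,W)$. The obstruction lies in $H^2(\pi,M)\subseteq\Br(U)[\ell]\otimes M$. It vanishes at every local point where $x$ is soluble. Fix $e_0\in B$. By Faddeev's exact sequence, each coordinate of the obstruction has the form
\[
\gamma+\sum_{e\neq e_0}\big((T-e)/(T-e_0),\psi_e\big)
\]
with $\gamma\in\Br(K)$ and $\psi_e\in H^1(K,\ZZ/\ell\ZZ)$. Evaluating at points that meet $e$ with multiplicity $1$ gives $\psi_e(\Frob_v)=0$ for almost all $v$, so $\psi_e=0$. For every $v$, the class $x$ is soluble at some point of $U(K_v)$. So $\gamma$ is everywhere locally trivial and hence is $0$.
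\end{proof}

Fix such a group $Y$ and a cocycle for each of its elements. Take $N$ and $K_1$ as in Lemma~\ref{L:adapted}. We will call a prime \defi{useful} if it splits completely in $K_1$ and satisfies the conclusions of that lemma. Define
\[
X:=Y+\iota(\OO(U)^\times\otimes M)\quad\text{and}\quad X_S:=Y+\iota(\OO_S^\times R\otimes M).
\]
The groups $X_S$ are finite.

Write $x\in X$ as $\lambda+\iota(c+f)$ with $\lambda\in Y$, $c\in K^\times\otimes M$ and $f\in R\otimes M$. By Lemma~\ref{L:adapted}(ii), we have
\begin{equation}\label{E:constant}
x(t)=\iota(c)
\end{equation}
whenever $t$ comes from an adapted pair at a useful prime. If $x=0$, then Lemma~\ref{L:adapted}(iii), the Chebotarev density theorem and (b) show that $c$ is trivial over $K_1$. So $x\mapsto c$ is a well-defined homomorphism
\[
c\colon X\to K_1^\times\otimes M .
\]
Its kernel $X^0$ is finite.

\subsection{Choice of local conditions}

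We enlarge $S_0$ in four steps. Each time we add a place $v$, we also choose a pair $(a_v,b_v)$ that defines a point $t_v\in U(K_v)$.

\emph{Step 1.} For each $x\in X^0-\calG$, add a new place $v$ and a point $t_v$ at which $x$ is not soluble. Add more places, with arbitrary pairs, so that the resulting set $S$ satisfies $X^0\subseteq X_S$ and the cocycles of $Y$ factor through $\pi_S$.

\emph{Step 2.} For each $e\in B$ with $\eta_e\neq1$, consider the product of the Hilbert symbols $(L_e(a_v,b_v),\eta_e)_v$ over the places chosen so far. If it is $1$, add a place $v$ with $\eta_e(\Frob_v)=-1$ and a coprime pair that meets $e$ with multiplicity $1$. This changes the product for $e$ and for no other point of $B$. Let $S'$ be the set obtained.

\emph{Step 3.} Fix $e_0\in B$, and nodes $e_1,\ldots,e_k$ whose vanishing cycles form a basis of $M$. Choose distinct useful primes $\q_1,\ldots,\q_k\notin S'$ in turn, so that $\q_i$ splits completely in the ray class field modulo $\q_1\cdots\q_{i-1}$ and in the field generated by the $\ell$-th roots of the units of $\OO_{S'\cup\{\q_1,\ldots,\q_{i-1}\}}$. Then $\q_i$ has a generator $\varpi_i$ that is $1$ modulo $\q_1\cdots\q_{i-1}$. At $\q_i$, choose a pair adapted to $e_i$, and scale it by a unit so that its value under $L_{e_0}$ is not an $\ell$-th power.

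Set $S_1:=S'\cup\{\q_1,\ldots,\q_k\}$. We have arranged the following:
\begin{itemize}
\item[(P1)] an element of $X^0$ that is soluble at $t_v$ for all $v\in S_1$ lies in $\Gamma$,
\item[(P2)] $\prod_{v\in S_1}(L_e(a_v,b_v),\eta_e)_v=-1$ whenever $\eta_e\neq1$,
\item[(P3)] $\OO_{S_1}^\times\subseteq\varpi_i^\ZZ\,(K_{\q_i}^\times)^\ell$ for $1\leq i\leq k$.
\end{itemize}
Step 3 does not disturb (P2) because $N$ is even.

\emph{Step 4.} Apply \S\ref{S:pairing} to each of the finitely many pairs $(\lambda,x)$ with $\lambda\in Y$, $x\in X_{S_1}$ and all $\Sigma_e(x)$ nonempty. Choose $S_2\supseteq S_1$ for which Lemma~\ref{L:sections} holds for all of them, and define each $\beta_{\lambda,x}$ using $S=S_2$. For $v\in S_2-S_1$, choose a coprime pair that meets no point of $B$.

\medskip

Let $N'$ be a common multiple of $N$ and of the orders of all the characters $\chi_e$ that arise. For $v\in S_2$, choose a neighborhood $\Omega_v$ of $(a_v,b_v)$ as in Theorem~\ref{T:Kai} on which the following are constant:
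\begin{itemize}
\item the solubility at $[a:b]$ of each element of $X_{S_1}$,
\item each of the functions $j_v$ that is defined at $t_v$,
\item the class of each $L_e(a,b)$ in $K_v^\times/(K_v^\times)^{N'}$, and its valuation if $v$ is finite.
\end{itemize}
This is possible by Lemma~\ref{L:continuity}(ii) and \S\ref{S:pairing}. We may shrink $\Omega_v$ so that $[a:b]$ is as close to $t_v$ as we like.

Let $Q$ be a finite set of useful primes outside $S_2$, with a node $e(\q)$ assigned to each $\q\in Q$. We say that a pair $(a,b)\in\OO_{S_2\cup Q}^2$ is \defi{$Q$-admissible} if it lies in $\Omega_v$ for all $v\in S_2$, it is adapted to $e(\q)$ at each $\q\in Q$, and the $L_e(a,b)$ generate distinct nonzero prime ideals $\p_e$ of $\OO_{S_2\cup Q}$. Such pairs exist for every $Q$ by Theorem~\ref{T:Kai}. For an admissible pair, $a$ and $b$ are coprime in $\OO_{S_2}$, and
\begin{equation}\label{E:valuations}
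\ord_{\p_e}L_e(a,b)=1,\qquad\ord_vL_e(a,b)\equiv0\pmod N\quad\text{for }v\notin S_1\cup\{\p_e\}.
\end{equation}
Also, the classes $\ell\lambda\in\Gamma$ with $\lambda\in Y$ are soluble at $[a:b]$ at every place.

\begin{lemma}\label{L:independent}
Let $(a,b)$ be $Q$-admissible and set $t:=[a:b]$. Let $\calM$ be the set of $x\in X_{S_1}$ such that
\begin{itemize}
\item[(M1)] $x$ is soluble at $t$ at all places in $S_2\cup\{\p_e:e\in B\}$,
\item[(M2)] $\beta_{\lambda,x}(a,b)=0$ for all $\lambda\in Y$.
\end{itemize}
Then $\calM$ is a group, and it depends on neither $Q$ nor $(a,b)$.
\end{lemma}
\begin{proof}
Solubility at the places of $S_2$ is independent of the pair by our choice of $\Omega_v$. By Lemma~\ref{L:criterion}(ii), $x$ is soluble at $\p_e$ exactly when $\sigma:=\Frob_{\p_e}$ has a fixed point in $\Sigma_e(x)$. In particular, (M1) implies that every $\Sigma_e(x)$ is nonempty, so (M2) makes sense.

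Suppose that $\Sigma_e(x)\neq\emptyset$. By (P2), (\ref{E:valuations}) and reciprocity, we have $\eta_e(\sigma)=-1$ whenever $\eta_e\neq1$. So $\Phi':=(\sigma-1)\Phi_e$ is independent of the pair, and $\Gal_K$ acts trivially on $\Phi_e/\Phi'$. Thus $\Gal_K$ acts on $\Sigma_e(x)/\Phi'$ by translations, through a homomorphism $\psi\colon\Gal_K\to\Phi_e/\Phi'$. The element $\sigma$ has a fixed point in $\Sigma_e(x)$ if and only if $\psi(\sigma)=0$. The homomorphism $\psi$ is killed by $N$ and is unramified outside $S_1$. By (\ref{E:valuations}) and Artin reciprocity, $\psi(\sigma)$ is determined by the classes of $L_e(a,b)$ in $K_v^\times/(K_v^\times)^N$ for $v\in S_1$. Hence (M1) is independent of $Q$ and $(a,b)$. The same is true of (M2) by (\ref{E:beta}).

To see that $\calM$ is a group, take $Q=\emptyset$. By Lemma~\ref{L:criterion}(i), (M1) then says that $x$ is soluble at $t$ at every place. For such $x$, any Selmer sections may be used in (\ref{E:beta2}), and so may any class attached to $x(t)$. Therefore, $\beta_{\lambda,x}(a,b)$ is additive in $x$.
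\end{proof}

We now choose $Q$. For a useful prime $\q\notin S_2$ and a node $e$, define the homomorphism
\[
h_{\q,e}\colon X_{S_1}\to\OO_\q^\times/(\OO_\q^\times)^\ell\cong\ZZ/\ell\ZZ,\qquad x\mapsto\ang{c(x),\delta_e}.
\]
By (\ref{E:constant}) and Lemma~\ref{L:adapted}(iii), a class $x\in X_{S_1}$ is soluble at a pair adapted to $e$ if and only if $h_{\q,e}(x)$ is trivial. If $x\notin X^0$, then (b) and the Chebotarev density theorem give a node $e$ and infinitely many $\q$ for which $h_{\q,e}(x)$ is nontrivial. Adding one prime at a time, each nontrivial on the kernel of the previous ones, we obtain a set $Q$ and nodes $e(\q)$ for which
\begin{equation}\label{E:Q}
(h_{\q,e(\q)})_{\q\in Q}\colon\ \calM/(\calM\cap X^0)\xrightarrow{\sim}\prod_{\q\in Q}\OO_\q^\times/(\OO_\q^\times)^\ell
\end{equation}
is an isomorphism.

\subsection{The descent}

\begin{prop}\label{P:descent}
With this choice of $Q$, let $(a,b)$ be $Q$-admissible and set $t:=[a:b]$. Then $\calS_t\subseteq\Gamma(t)$.
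\end{prop}
\begin{proof}
Take $z\in\calS_t$. By induction on the order of $z$, we may assume that $\ell z\in\Gamma(t)$. The group $\calD$ is divisible, and $\calD(t)\subseteq\calS_t$ by Lemma~\ref{L:tate}. So after subtracting an element of $\calD(t)$ from $z$, Lemma~\ref{L:lift} lets us write
\[
z=\lambda(t)+\iota(w)\qquad\text{with }\lambda\in Y\text{ and }w\in K^\times\otimes M .
\]

We first claim that $\ord_v(w)=0$ for all $v\notin S_1\cup\{\p_e:e\in B\}$. Suppose that $v\notin Q$, so $t$ meets no point of $B$ at $v$. Both $z$ and $\lambda(t)$ vanish over $K_v$, and hence so does $\iota(w)$. Thus $w$ comes from $H^0(K_v,W_t)$ under the connecting map. It is unramified because $W_t$ is.

Now suppose that $v=\q\in Q$. Again $\iota(w)$ vanishes over $K_\q$, so $\ord_\q(w)\in\FF_\ell\delta_{e(\q)}$ by Lemma~\ref{L:adapted}(iii). By (\ref{E:Q}), there is an $x'\in\calM$ whose image is nontrivial at $\q$ and trivial at the other primes of $Q$. By (M1) and Lemma~\ref{L:criterion}(i), $x'$ is soluble at $t$ at every place except $\q$. By (M2) and Lemma~\ref{L:duality}(ii), the class $\ang{c(x'),\ord_\q(w)}$ is trivial at $\q$. Since $\ang{c(x'),\delta_{e(\q)}}$ is not, we have $\ord_\q(w)=0$. This proves the claim.

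The ring $\OO_{S_1}$ is a PID. By the claim and (\ref{E:valuations}), we can write
\[
w=f(t)+L_{e_0}(a,b)\otimes m\qquad\text{with }f\in\OO_{S_1}^\times R\otimes M\text{ and }m\in M .
\]
Set $x:=\lambda+\iota(f)\in X_{S_1}$. The class $z$ vanishes at the prime $\q_i$ of Step 3. So by (\ref{E:constant}) and Lemma~\ref{L:adapted}(iii), the product
\[
\ang{c(x),\delta_{e_i}}\cdot L_{e_0}(a,b)^{\ang{m,\delta_{e_i}}}
\]
is trivial in $K_{\q_i}^\times/(K_{\q_i}^\times)^\ell$. The first factor is a power of the uniformizer $\varpi_i$ by (P3), while $L_{e_0}(a,b)$ has the class of a unit that is not an $\ell$-th power. Hence $\ang{m,\delta_{e_i}}=0$ for all $i$. So $m=0$ and $z=x(t)$.

In particular, $x$ is soluble at $t$ at every place. It satisfies (M2) by Lemma~\ref{L:duality}(i), so $x\in\calM$. Since $x$ is soluble at the primes of $Q$, the injectivity of (\ref{E:Q}) gives $x\in X^0$. Finally, (P1) gives $x\in\Gamma$.
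\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

Set $\rho:=\dim H^1(U,V)$. Choose cocycles that represent a basis of $H^1(U,V)$, and let $P$ be the image of the resulting homomorphism $\pi\to V^\rho\rtimes\GL(\Lambda)$. It is a compact $\ell$-adic Lie group, and it is pro-$\ell$ by (a). So $\Hom(P,\ZZ/\ell\ZZ)$ is a finite subgroup $\Delta$ of $\OO(U)^\times/(\OO(U)^\times)^\ell$.

\begin{lemma}\label{L:injective}
Take $t\in U(K)$ for which evaluation $\Delta\to K^\times/(K^\times)^\ell$ is injective. Then $\Gal_K$ and $\pi$ have the same image in $\GL(V)$, and $H^1(U,V)\to H^1_f(K,V_t)$ is injective.
\end{lemma}
\begin{proof}
Specialization lands in $H^1_f(K,V_t)$ by Lemma~\ref{L:tate}. By assumption, $\Gal_K$ surjects onto the Frattini quotient of $P$, and hence onto $P$. Both claims follow, since the action on $V$ and our cocycles factor through $P$.
\end{proof}

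Take points $t_v\in U(K_v)$ at finitely many places. Choose $S_0$ as in \S\ref{S:main} so that it contains these places and so that $\Delta$ is represented by elements of $\OO_{S_0}^\times R$. Proposition~\ref{P:descent} gives $t=[a:b]\in U(K)$, as close to the $t_v$ as we like, with $\calS_t\subseteq\Gamma(t)$.

Suppose that an element of $\OO_{S_0}^\times R$ takes an $\ell$-th power value at $t$. Its valuations at the primes $\p_e$ show that its component in $R$ is an $\ell$-th power, and then its constant component is one too. So Lemma~\ref{L:injective} applies to $t$.

The group $\calS_t$ is divisible and $\Gamma/\calD$ is finite, so $\calS_t=\calD(t)$. The kernel of $H^1_f(K,V_t)\to\calS_t$ is a lattice, and hence
\[
\dim H^1_f(K,V_t)=\operatorname{corank}\calS_t\leq\operatorname{corank}\calD\leq\rho .
\]
Therefore, the injection $H^1(U,V)\to H^1_f(K,V_t)$ is an isomorphism. This proves Theorem~\ref{T:main}.

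\section{Proof of Theorems~\ref{T:abelian}, \ref{T:jacobian} and \ref{T:CY}}

\subsection{Abelian varieties}

The Weil pairing is perfect on $\Lambda:=T_\ell A$, and $V$ is geometric. By \cite[Example~3.11]{BK}, the $\ell^\infty$-Selmer group of $A_t$ has corank
\[
\dim H^1_f(K,V_t)=\operatorname{rank}A_t(K)+\operatorname{corank}\Sha(A_t/K)[\ell^\infty].
\]
So the first claim of Theorem~\ref{T:abelian} follows from Theorem~\ref{T:main}.

Suppose that $\rho=r$. For $t$ as in Theorem~\ref{T:main}, the isomorphism $A(K(T))\otimes\QQ_\ell\to H^1_f(K,V_t)$ factors through the subspace $A_t(K)\otimes\QQ_\ell$. This gives (ii).

Suppose that $\rho>r$. The hypothesis of Lemma~\ref{L:injective} holds outside a thin set, and there the Selmer corank is at least $\rho$. So the $t$ in (ii) form a thin set. A thin set is not dense \cite[Theorem~3.5.3]{Se2}, so (ii) fails. This proves Theorem~\ref{T:abelian}.

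\subsection{Jacobians}

Take $J$ as in Theorem~\ref{T:jacobian}, and set $\ell:=2$ and $\Lambda:=T_2J$. Let $B$ consist of the $4g+2$ distinct points $0$, $\infty$, $a_i$ and $a_i/c$. The branch points of the curve are defined over $K(T)$, so (a) holds. At each $e\in B$, exactly two branch points collide, and they do so transversally. So $\tau_e$ is the square of the Dehn twist about the curve lying over a short arc between them. It is a transvection, which gives (c). Modulo $2$, the vanishing cycle is the point of $J[2]$ defined by the two colliding branch points. The pairs $\{T,a_i\}$ give a basis of $J[2]$, so (b) holds.

We now compute $\rho$. By the Euler characteristic formula,
\[
\dim H^1_!(U_\Kbar,V)=\sum_{e\in B}\operatorname{rank}(\tau_e-1)-2\dim V=2 .
\]
Let $\mathcal X$ be the minimal resolution over $\Kbar$ of the double cover of $\PP^1\times\PP^1$ defined by our equation. Over $x=0$ the equation becomes $y^2=cda_1\cdots a_{2g}T^2$, which gives two curves $Z_0^\pm$ on $\mathcal X$. Over $x=\infty$ we similarly obtain two curves $Z_\infty^\pm$, defined over $K(\sqrt d)$.

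The divisors $Z_0^+-Z_0^-$ and $Z_\infty^+-Z_\infty^-$ lie in different fibers of $x\colon\mathcal X\to\PP^1$. So they are orthogonal, and they have negative self-intersection by Zariski's lemma. The hyperelliptic involution negates them. It preserves a Weierstrass section and each component of each fiber of $T\colon\mathcal X\to\PP^1$, so both divisors are orthogonal to these curves. By the Shioda--Tate formula, they define independent points of $J(\Kbar(T))$. Their Kummer classes therefore span $H^1_!(U_\Kbar,V)$, and $\Gal_K$ acts on them by the quadratic characters of $cda_1\cdots a_{2g}$ and $d$. By Lemma~\ref{L:tate}, both $\rho$ and the rank of $J(K(T))$ equal $r$.

Take $t$ as in Theorem~\ref{T:main}. As above, $J_t(K)$ has rank $r$ and $\Sha(J_t/K)[2^\infty]$ is finite. The image of $\Gal_K$ contains transvections along the basis $\delta_{a_1},\ldots,\delta_{a_{2g}}$, and $\ang{\delta_{a_i},\delta_{a_j}}$ is odd for $i\neq j$. A geometric endomorphism of $J_t$ commutes with a power of each of these transvections. It thus has every $\delta_{a_i}$ as an eigenvector, all with the same eigenvalue. So it acts on $\Lambda$ as a scalar and lies in $\ZZ$. This proves Theorem~\ref{T:jacobian}.

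\subsection{Calabi--Yau varieties}

Let $B$ consist of $\infty$ and the values of $h/h'$ at the points where $n$ of the $h_i$ vanish. Set $h_0:=d(h-th')$. For $t\notin B$, the hyperplanes defined by $h_0,\ldots,h_{2n+1}$ are in general position. Let $V$ be the local system with fibers $H^n(X_{t,\Kbar},\QQ_2(\frac{n+1}2))$.

Extracting square roots of the ratios of the $h_i$ gives a smooth complete intersection $\tilde X_t$ of $n+1$ quadrics in $\PP^{2n+1}$. It is a Galois cover of $\PP^n$ with group $(\ZZ/2\ZZ)^{2n+1}$, and $V_t$ is an eigenspace in its middle cohomology. So $V$ is geometric, and Poincar\'e duality gives it a nondegenerate alternating pairing.

Let $C_t$ be the complement of the hyperplanes over $\Kbar$, and let $\mathcal L$ be the rank one $\ZZ_2$-local system on $C_t$ defined by the double cover. Set $\Lambda_t:=H^n_c(C_t,\mathcal L(\frac{n+1}2))$. Since $C_t$ is smooth and affine, we have $H^{n-1}_c(C_t,\FF_2)=0$. So $\Lambda_t$ is a lattice in $V_t$. The group $\Lambda_t/2\Lambda_t$ embeds in $H^n_c(C_t,\FF_2)$, whose dual $H^n(C_t,\FF_2)$ is spanned by cup products of the Kummer classes of the $h_i/h_j$, cf.~\cite[Chapter~5]{OT}. These classes are defined over $U$, so (a) holds.

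We next describe the local monodromy. After $h_0$ is divided by $t$, the arrangement stays in general position at $t=\infty$. Hence $\tau_\infty=-1$. At a finite $e\in B$, exactly one set of $n+1$ hyperplanes becomes concurrent, and any $n$ of them remain independent. So $\tilde X_e$ has only ordinary double points, and the covering group permutes them transitively. The span of their vanishing cycles is a quotient of a representation induced from a character. Since the group is abelian, each of its characters occurs there at most once. By the Picard--Lefschetz formula, $\tau_e-1$ has rank at most one on $V$.

For finite $e$ we can thus write $\tau_e=1+2N_e$, where $N_e=c_e\ang{\ \cdot\ ,\delta_e}\delta_e$ preserves $\Lambda$, the vector $\delta_e\in\Lambda$ is primitive, and $c_e\in\QQ_2$. Take the $\tau_e$ to be standard topological generators with $\prod_{e\in B}\tau_e=1$. Reducing this relation modulo $4$ gives
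\[
\sum_{e\neq\infty}N_e\equiv1\pmod 2 .
\]
Therefore, the $\delta_e$ span $\Lambda$ and the functionals $c_e\ang{\ \cdot\ ,\delta_e}$ span its dual.

It remains to make the pairing perfect. Over $\mathbb C$, the local system $\Lambda$ and its pairing are defined on the space of unordered $(2n+2)$-tuples of linear forms in general position. Each $\tau_e$ with $e\neq\infty$ is a meridian of the irreducible divisor along which $n+1$ of the forms become dependent. So the $N_e$ are conjugate under isometries of $\Lambda$. They are thus all nonzero, and the $c_e$ all have the same valuation. Rescale the pairing so that the $c_e$ are units. Then $y\mapsto\ang{\ \cdot\ ,y}$ maps $\Lambda$ onto its dual, so the pairing is perfect. Conditions (b) and (c) now hold, and $\Lambda$ is split nodal.

Finally, changing $d$ twists the finite-dimensional representation $H^1(\pi^g,V)$ of $\Gal_K$ by a quadratic character. So $H^1(U,V)=0$ for all $d$ outside finitely many square classes. Theorem~\ref{T:CY} now follows from Theorem~\ref{T:main}.

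\end{document}
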